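\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[breaklinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\vs}{\vspace{2mm}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ii}{{\rm i}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bl}{\mathbf{l}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\sH}{\mathscr{H}}
\newcommand{\sF}{\mathscr{F}}
\newcommand{\sD}{\mathscr{D}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\PSL}{\mathrm{PSL}_2}
\newcommand{\tJ}{\widetilde{J}}

\begin{document}

\title[Quantum universal Teichm\"uller space from the Virasoro vacuum]{Quantum universal Teichm\"uller space \\ from the Virasoro vacuum}
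\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The universal Teichm\"uller space is a chiral half of the phase space of 3d gravity on a disc for negative cosmological constant. It has two well-known quantizations: one by shear coordinates and the quantum dilogarithm, and one by the vacuum representation of the Virasoro algebra. We identify the two for every central charge $c=1+6(b+b^{-1})^2>1$, including the strongly coupled range $|b|=1$. The vacuum Hilbert space carries a unique diffeomorphism covariant family of self-adjoint operators, indexed by quadruples of points of the circle, that satisfies the Chekhov-Fock relations. The operators of the Farey tessellation act irreducibly, and the Ptolemy-Thompson group is unitarily implemented. Conversely, the quantum Teichm\"uller space of an ideal polygon is recovered from the Virasoro representation alone: its von Neumann algebra is the commutant of the diffeomorphisms that fix the vertices.
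\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
\label{sec:intro}

Let $\Diff$ be the group of orientation preserving diffeomorphisms of the circle $S^1=\R\cup\{\infty\}$. The quotient $\PSL(\R)\backslash\Diff$ is the smooth part of the universal Teichm\"uller space. Two copies of it form the phase space of 3d gravity with negative cosmological constant when space is a disc \cite{BH} \cite{SK}. It has been quantized in two ways. As a coadjoint orbit \cite{Wi} \cite{AS}, it leads to the vacuum representation $\sH_c$ of the Virasoro algebra, on which $\Diff$ acts by a projective unitary representation $U$. On the other hand, Penner \cite{P} parametrized a point $\gamma$ by the shear coordinates $\log{\rm cr}(\gamma a)$, where
\begin{align}
\label{eq:cr}
{\rm cr}(a)=\frac{(a_2-a_1)(a_4-a_3)}{(a_3-a_2)(a_4-a_1)}
\end{align}
and $a=(a_1,a_2,a_3,a_4)$ runs over the quadrilaterals of the Farey tessellation. The methods of Kashaev \cite{Ka} and of Chekhov and Fock \cite{CF} turn these coordinates into an infinite Heisenberg system. Its symmetry group is the Ptolemy-Thompson group $\mathsf{T}$, which acts through the quantum dilogarithm \cite{FG} \cite{FS} \cite{K16}.

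\vs

An infinite Heisenberg system has many inequivalent representations, so the second quantization does not come with a preferred Hilbert space. Nor does it come with an action of $\Diff$. Frenkel and Kim \cite{FKi} modeled it on an infinite tensor power of the basic representation of the quantum plane. In his work on 3d gravity and the quantum pseudo-K\"ahler plane, Kim \cite{Kim} lists the quantum universal Teichm\"uller space and the relationship to 2d conformal field theory among the problems to be investigated, and asks about the resulting representations of $\mathsf{T}$. The present paper takes up these problems for the original quantum Teichm\"uller theory, that is, for negative cosmological constant.

\vs

A relationship between Teichm\"uller spaces and the Virasoro algebra at the quantum level has been expected since the work of Verlinde \cite{V}. For surfaces of finite type it is formulated in terms of conformal blocks; see \cite{Te07}, and \cite{BGKRX} for a recent construction on the side of Liouville theory. For the disc, the Weil-Petersson form of the orbit has been computed in shear coordinates \cite{P} \cite{SWW}, and the algebra of consecutive cross-ratios is known as a lattice analog of the Virasoro algebra \cite{FT}. To our knowledge, however, the shear coordinates had not been constructed as self-adjoint operators on $\sH_c$. The difficulty is that they depend on the values of $\gamma$ at sharp points, and are nonlocal and nonlinear in the stress tensor.

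\vs

Throughout the paper we fix $c>1$ and write
\begin{align}
\label{eq:c}
c=1+6Q^2,\qquad Q=b+b^{-1}>0,\qquad |b|\le 1.
\end{align}
Thus $0<b\le1$ if $c\ge25$, while $|b|=1$ and ${\rm Re}\,b>0$ if $1<c\le25$. We use Faddeev's quantum dilogarithm \cite{F} in the normalization
\begin{align}
\label{eq:Phi}
\Phi(z)=\Phi_b(z)=\exp\left(-\frac14\int_{\R+\ii0}\frac{e^{-\ii pz}}{\sinh(\pi bp)\sinh(\pi p/b)}\,\frac{dp}{p}\right),\qquad |{\rm Im}\,z|<\pi Q.
\end{align}
This is $\Phi^{b^2}(bz)$ in the notation of \cite{Kim}. In the strongly coupled range $1<c<25$ of \cite{FKV} it is a ratio of two compact quantum dilogarithms, and the exponentiated coordinates are normal operators that are not self-adjoint.

\begin{theorem}[the main result; see Thm.\ref{thm:main} for more detail]
For every $c>1$ there is a unique family of self-adjoint operators $\bx(a)$ on $\sH_c$, indexed by the cyclically ordered quadruples $a$ in $S^1$, such that
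$$
U(\gamma)\,\bx(a)\,U(\gamma)^*=\bx(\gamma a),\qquad\forall\gamma\in\Diff,
$$
and such that the Chekhov-Fock commutation relations and flip formulas for $\Phi_b$ hold on every ideal polygon. The operators of the Farey tessellation act irreducibly on $\sH_c$, and the action of $\mathsf{T}$ on them is unitarily implemented. For each finite set $\Pi\subset S^1$, the operators $\bx(a)$ with $a\subset\Pi$ generate the commutant of $\{U(\gamma):\gamma\text{ fixes }\Pi\text{ pointwise}\}$.
\end{theorem}

So the Chekhov-Fock algebra of a polygon is an exact subalgebra of the Virasoro theory, and the Virasoro representation determines it. In particular, the quantum dilogarithm and the relation between $c$ and $b$ in eq.\eqref{eq:c} can be read off from the restriction of $U$ to the stabilizers of finite sets.

\vs

The proof starts from a free field $\varphi$ and its screening charges $\int_Ie^{b\varphi}$. It is a known idea in Liouville theory that the charges of adjacent intervals generate a quantum plane, and that their sum is governed by the quantum dilogarithm; see Teschner \cite{Te03}. To make it rigorous one needs these operators to be normal. We obtain normality from the fact that the stabilizer of three points acts irreducibly on $\sH_c$. This gives the cross-ratios that involve the point $\infty$. The cyclic symmetry, whose counterpart in \cite{FKi} comes from dual representations, comes here from the M\"obius invariance of the vacuum and a comparison of two triangulations of a pentagon. The commutant is computed by a scaling limit at the vertices. We use no result of \cite{Kim} or \cite{KS}, and we make no claim about positive cosmological constant.

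\section{The Chekhov-Fock quantization of ideal polygons}
\label{sec:CF}

We need the following standard properties of $\Phi$; see \cite[Appendix]{FKV}. It is meromorphic on $\mathbb{C}$, holomorphic for ${\rm Im}\,z>-\pi Q$, and has a pole at $-\pi\ii Q$. It has modulus one on $\R$, and tends to $1$ as ${\rm Re}\,z\to-\infty$, uniformly in horizontal strips. With $G(z):=e^{\ii z^2/4\pi}$,
\begin{align}
\label{eq:Phi_properties}
\Phi(z+2\pi\ii b)=(1+e^{\pi\ii b^2}e^{bz})\,\Phi(z),\qquad \Phi(z)\,\Phi(-z)=\Phi(0)^2\,G(z)^{-1}.
\end{align}

\vs

For self-adjoint operators, a relation $[A,B]=\ii\kappa$ always means the Weyl relation $e^{\ii tA}Be^{-\ii tA}=B-t\kappa$ for all $t\in\R$. Real linear combinations of such operators are understood as their self-adjoint closures. If $[p,r]=2\pi\ii$, then $G(r)pG(r)^{-1}=p+r=G(p)^{-1}rG(p)$. So eq.\eqref{eq:Phi_properties} yields
\begin{align}
\label{eq:two_forms}
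\Phi(-r)^{-1}\,p\,\Phi(-r)=\Phi(r)(p+r)\Phi(r)^{-1},\qquad \Phi(-p)^{-1}(p+r)\Phi(-p)=\Phi(p)\,r\,\Phi(p)^{-1}.
\end{align}
Inner products are linear in the second variable.

\vs

We regard a finite set $\Pi\subset S^1$ as an ideal polygon. Tuples of points of $S^1$ are always cyclically ordered. Let $j,k$ be diagonals of a triangulation of $\Pi$. If $j=\{u,v\}$ and $k=\{u',v\}$ are sides of a triangle $(u,u',v)$, put $\varepsilon_{jk}=1=-\varepsilon_{kj}$. In all other cases put $\varepsilon_{jk}=0$.

\begin{definition}[quantum cross-ratio]
\label{def:CF}
A \emph{quantum cross-ratio} with parameter $b$ is a family of self-adjoint operators $\bx(a_1,a_2,a_3,a_4)$ on a Hilbert space, satisfying the conditions below. Given a triangulation, we write $\bx_j=\bx(a_1,a_2,a_3,a_4)$ if $j=\{a_2,a_4\}$ and the two triangles adjacent to $j$ form the quadrilateral $(a_1,a_2,a_3,a_4)$.
\begin{itemize}
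\item[\rm (CF1)] $\bx(a_2,a_3,a_4,a_1)=-\bx(a_1,a_2,a_3,a_4)$. In particular $\bx_j$ is well defined.
\item[\rm (CF2)] $[\bx_j,\bx_k]=2\pi\ii\,\varepsilon_{jk}$ for every triangulation of every polygon.
\item[\rm (CF3)] After the flip at $k$, the operator of a diagonal $j\neq k$ becomes
$$
\bx_j'=\Phi(\bx_k)\,\big(\bx_j+\max(\varepsilon_{jk},0)\,\bx_k\big)\,\Phi(\bx_k)^{-1}.
$$
\end{itemize}
\end{definition}

These are the relations of \cite{CF} \cite{FG} for the logarithmic coordinates $b\,\bx_j$, with $\hbar=b^2$. Let $\cX(\Pi)$ be the von Neumann algebra generated by the $\bx(a)$ with $a\subset\Pi$. Any two triangulations are connected by flips, so $\cX(\Pi)$ is generated by the $\bx_j$ of any one triangulation.

\vs

The next lemma is a version of the well-known formula behind the decomposition of the tensor square in \cite{FKi}; see also \cite{W} \cite{FKV}.

\begin{lemma}[the sum of the generators of the quantum plane]
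\label{lem:sum}
If $[u,v]=2\pi\ii$ and $y=v-u$, then the normal operator $\Phi(y)^{-1}e^{bu}\Phi(y)$ extends the operator $e^{bu}+e^{bv}$ defined on ${\rm Dom}(e^{bu})\cap{\rm Dom}(e^{bv})$.
\end{lemma}

\begin{proof}
By the Stone-von Neumann theorem we may work with vector-valued functions of $y\in\R$, with $u=2\pi\ii\,\partial_y$ and $v=GuG^{-1}$. By the Paley-Wiener theorem, ${\rm Dom}(e^{bu})$ is the Hardy space of the strip $0<{\rm Im}\,y<2\pi\,{\rm Re}\,b$, and $(e^{bu}\xi)(y)=\xi(y+2\pi\ii b)$. If $\xi$ is in both domains, then $\xi$ and $G^{-1}\xi$ belong to this Hardy space, and
$$
(e^{bu}\xi+e^{bv}\xi)(y)=(1+e^{\pi\ii b^2}e^{by})\,\xi(y+2\pi\ii b).
$$
On the closed strip $\Phi$ is holomorphic, and $|\Phi|\le C(1+|G^{-1}|)$ by its asymptotics and eq.\eqref{eq:Phi_properties}. So $\Phi\xi$ belongs to the Hardy space, and the difference equation finishes the proof.
\end{proof}

\begin{lemma}[cancellation]
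\label{lem:cancel}
If $[s,p]=[s',p]=2\pi\ii$ and $\Phi(s)^{-1}p\,\Phi(s)=\Phi(s')^{-1}p\,\Phi(s')$, then $s=s'$.
\end{lemma}

\begin{proof}
Exponentiate and multiply by $e^{-\ii tp}$ on the right. This gives $F_t(s)=F_t(s')$, where $F_t(y)=\Phi(y)^{-1}\Phi(y+2\pi t)$. Suppose that $y,y'\in\R$ satisfy $F_t(y)=F_t(y')$ for all $t$. Letting $t\to-\infty$ gives $\Phi(y)=\Phi(y')$, so $y-y'$ is a period of $\Phi$. As $\Phi$ is nonconstant and has a limit at $-\infty$, we get $y=y'$. So $y\mapsto(F_t(y))_{t\in\mathbb{Q}}$ is a continuous injection. Applying a Borel left inverse of it gives $s=s'$.
\end{proof}

\section{The Virasoro vacuum and the commutant of a polygon}
\label{sec:Virasoro}

Let $\sH_c$ be the Hilbert space completion of the irreducible Virasoro module of central charge $c$ and lowest weight $0$, with vacuum vector $\Omega$. For a smooth real vector field $f$ on $S^1$, let $T(f)=\sum_n\hat f_nL_n$ be the smeared stress tensor. For an open interval $I$, let $\cV(I)$ be the von Neumann algebra generated by the $T(f)$ with ${\rm supp}f\subset I$. Write $I'$ for the interior of the complement of $I$. We use the following known facts.

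\begin{itemize}
\item[(V1)] (\cite{GW} \cite{TL}) Finite energy vectors $\xi$ form a core for the self-adjoint operator $T(f)$, and satisfy $\|T(f)\xi\|\le C_\xi\|f\|_{H^{3/2}}$. There is a strongly continuous irreducible projective unitary representation $U$ of $\Diff$ with $U(\exp f)=e^{\ii T(f)}$. It preserves the Fr\'echet space $C^\infty(L_0)$ of smooth vectors and is differentiable on it. The group $\PSL(\R)$ fixes the line $\mathbb{C}\Omega$.
\item[(V2)] (\cite{BS} \cite{CKLW}) The vector $\Omega$ is cyclic for each $\cV(I)$, one has $U(\gamma)\cV(I)U(\gamma)^*=\cV(\gamma I)$, and Haag duality $\cV(I)'=\cV(I')$ holds.
\item[(V3)] (Carpi \cite{C}) The net $\cV$ is minimal. That is, if von Neumann subalgebras $\mathcal{N}(I)\subset\cV(I)$ increase with $I$ and are covariant under $\PSL(\R)$, then either $\mathcal{N}(I)=\mathbb{C}$ for all $I$, or $\mathcal{N}(I)=\cV(I)$ for all $I$.
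\end{itemize}

\begin{definition}[the commutant of a polygon]
For a finite set $\Pi\subset S^1$ with at least two points, let $\cC(\Pi)$ be the algebra of bounded operators that commute with $\cV(I)$ for every component $I$ of $S^1\setminus\Pi$.
\end{definition}

By Haag duality,
\begin{align}
\label{eq:C_local}
\cC(\Pi)\subset\cV(I)\qquad\text{whenever }\Pi\subset\overline{I}.
\end{align}

\begin{lemma}
\label{lem:stabilizer}
$\cC(\Pi)$ is the commutant of the operators $U(\gamma)$ with $\gamma$ fixing $\Pi$ pointwise.
\end{lemma}

\begin{proof}
One inclusion is clear. For the other, let $f$ be a smooth vector field vanishing on $\Pi$. A distribution in $H^{-3/2}$ supported on $\Pi$ is a combination of delta functions, because $\delta'\notin H^{-3/2}$. By the Hahn-Banach theorem, $f$ is therefore an $H^{3/2}$-limit of smooth fields $f_n$ vanishing near $\Pi$. By (V1), $T(f_n)\to T(f)$ on a common core, so $e^{\ii T(f_n)}\to e^{\ii T(f)}$ strongly. Hence $e^{\ii T(f)}$ commutes with $\cC(\Pi)$.

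A diffeomorphism fixing $\Pi$ is joined to the identity by linear interpolation in the angle coordinate. So it is the time one map of a time dependent vector field vanishing on $\Pi$, and thus a $C^\infty$-limit of products of maps $\exp f$ as above.
\end{proof}

The next lemma is the injectivity of Berezin symbols for the coherent states $U(\gamma)\Omega$.

\begin{lemma}
\label{lem:symbol}
If $Z$ is bounded and $\langle U(\gamma)\Omega,ZU(\gamma)\Omega\rangle=0$ for all $\gamma\in\Diff$, then $Z=0$.
\end{lemma}

\begin{proof}
Let $\mathcal{B}$ be the space of continuous sesquilinear forms $B$ on $C^\infty(L_0)$ with $B(U(\gamma)\Omega,U(\gamma)\Omega)=0$ for all $\gamma$. Replace $\gamma$ by $\exp(tf)\gamma$, differentiate at $t=0$, and take complex linear combinations. This shows that for $B\in\mathcal{B}$ and $n\in\mathbb{Z}$ the form
$$
B_n(\xi,\eta):=B(L_{-n}\xi,\eta)-B(\xi,L_n\eta)
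$$
belongs to $\mathcal{B}$. For $n>0$ we have $B(\Omega,L_{-n}\eta)=-B_{-n}(\Omega,\eta)$. By induction on the energy of $\eta$, it follows that $B(\Omega,\eta)=0$ for all $B\in\mathcal{B}$ and all finite energy $\eta$. The identity $B(L_{-n}\xi,\eta)=B_n(\xi,\eta)+B(\xi,L_n\eta)$ then gives $B(\xi,\eta)=0$, by induction on the energy of $\xi$. Apply this to $B(\xi,\eta)=\langle\xi,Z\eta\rangle$.
\end{proof}

Let $a$ be an $n$-tuple and $Z\in\cC(a)$. For any $n$-tuple $a'$ put
\begin{align}
\label{eq:transport}
Z(a'):=U(\gamma)ZU(\gamma)^*\in\cC(a'),\qquad\text{where }\gamma a=a'.
\end{align}
By Lem.\ref{lem:stabilizer} this does not depend on the choice of $\gamma$. It is strongly continuous in $a'$.

\begin{corollary}[three and four points]
\label{cor:34}
{\rm (1)} If $|\Pi|\le3$, then $\cC(\Pi)=\mathbb{C}$.

{\rm (2)} If $Z\in\cC(a_1,a_2,a_3,a_4)$, then $Z(a_3,a_4,a_1,a_2)=Z$.
\end{corollary}

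\begin{proof}
By Lem.\ref{lem:symbol}, an element $Z\in\cC(a)$ is determined by the function $a'\mapsto\langle\Omega,Z(a')\Omega\rangle$, which is invariant under $\PSL(\R)$. For at most three points this function is constant, which gives (1). For four points, the hyperbolic rotation by $\pi$ about the intersection of the two diagonals sends $(a_1',a_2',a_3',a_4')$ to $(a_3',a_4',a_1',a_2')$. So the two operators in (2) have the same function.
\end{proof}

\section{The free field realization of $\sH_c$}
\label{sec:free_field}

Let $\sF$ be the symmetric Fock space over a Hilbert space with orthonormal basis $e_1,e_2,\ldots$, with vacuum $\Omega$. Let $E$ be the grading operator for which $e_n$ has degree $n$. Put $w(x)=(\ii-x)/(\ii+x)$. For a measure $\rho$ on $\R$ consider the formal sum
$$
u_\rho:=\sum_{n\ge1}\sqrt{2/n}\,\Big(\int w^n\rho\Big)e_n.
$$
For real $\rho\in C_c^\infty(\R)$ with $\int\rho=0$, let $\varphi(\rho)=a^\dagger(u_\rho)+a(u_\rho)$ be the self-adjoint field operator. Then
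$$
\langle\Omega,\varphi(\rho)\varphi(\rho')\Omega\rangle=-2\iint\log(x-y-\ii0)\,\rho(x)\rho'(y)\,dx\,dy.
$$
Define the current and the Weyl operators by $J(f)=-\frac1{4\pi}\varphi(f')$ and $W(f)=e^{\ii J(f)}$. They satisfy
\begin{align}
\label{eq:W}
[J(f),J(g)]=\frac{\ii}{4\pi}\int fg',\qquad W(f)\varphi(\rho)W(f)^*=\varphi(\rho)+\int f\rho.
\end{align}
The map $W$ extends strongly continuously to real $f\in H^{1/2}(\R)$. Let $\cA(I)$ be the von Neumann algebra generated by the $W(f)$ with $f\in C_c^\infty(I)$. Let $T_0$ be the stress tensor $\frac1{8\pi}{:}\varphi'^{\,2}{:}$, and $U_0$ the corresponding representation of $\Diff$. Following Buchholz and Schulz-Mirbach \cite[\S4]{BS}, for compactly supported vector fields $f$ and diffeomorphisms $\gamma$ of $\R$ we put
$$
T(f):=T_0(f)+QJ(f'),\qquad U(\gamma):=U_0(\gamma)\,W(Q\log\gamma').
$$
Then $U$ is a projective representation with generators $T(f)$, and
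\begin{align}
\label{eq:U}
U(\gamma)\varphi(\rho)U(\gamma)^*=\varphi(\gamma_*\rho)+Q\int\rho\log\gamma'.
\end{align}
We use the following standard facts; see \cite{BS} and \cite[\S\S2--3]{Tan}.

\begin{itemize}
\item[(F1)] For real $a<a'$, the commutant of $\cA(-\infty,a)\cup\cA(a',\infty)$ is $\cA(a,a')$. For a half-line $K$, the modular group of $(\cA(K),\Omega)$ consists of the dilations of $K$.
\item[(F2)] For smooth $f$ and $\gamma$, the operators $W(f)$ and $U_0(\gamma)$ preserve $C^\infty(E)$. The generator $P\ge0$ of translations has kernel $\mathbb{C}\Omega$. The operators $J(f)(1+P)^{-1}$ and $T(f)(1+P)^{-1}$ are bounded by Schwartz seminorms of $f$, so the fields preserve $C^\infty(P)$.
\item[(F3)] Let $e$ be the projection onto the closed subspace generated from $\Omega$ by polynomials in the $T(f)$. Functions $f$ supported in any one interval generate the same subspace. The projection $e$ commutes with the $T(f)$, translations and dilations. Its range is identified with $\sH_c$, compatibly with $\Omega$, $T$ and $U$. If ${\rm supp}f\subset I$, then $e^{\ii T(f)}\in\cA(I)$.
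\end{itemize}

We need the following auxiliary statement. We know no published proof, so we give one. Its first half follows the scaling argument of the L\"uscher-Mack theorem \cite{M}.

\begin{proposition}
\label{prop:cyclic}
One has $e=1$. Consequently $\sF=\sH_c$, and $\cV(K)=\cA(K)$ for every open half-line $K$.
\end{proposition}

\begin{proof}
For a half-line $K$, the subalgebra of $\cA(K)$ generated by $T$ is invariant under the modular group. Takesaki's theorem \cite{Tak} gives $e\cA(K)e=\cV(K)$, as algebras on $e\sF$. So the second assertion follows from the first. It also follows that $eW(f)e$ and $eW(g)e$ commute if ${\rm supp}f$ lies to the left of ${\rm supp}\,g$. By differentiation, the same holds for the operators $\tJ(f):=eJ(f)e$ on $eC^\infty(P)$.

\vs

Thus the vector-valued tempered distribution $(f,g)\mapsto[\tJ(f),\tJ(g)]\Omega$ is supported on the diagonal. It is uniquely a finite sum
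$$
[\tJ(f),\tJ(g)]\Omega=\sum_k\xi_k\Big(t\mapsto\partial_s^k\big(f(t+s)g(t-s)\big)\big|_{s=0}\Big),
$$
where the $\xi_k$ are vector-valued tempered distributions on $\R$. By antisymmetry only odd $k$ occur. By translation covariance, $\|\xi_k(h)\|^2=\int|\hat h|^2d\mu_k$ for a locally finite positive measure $\mu_k$. By dilation covariance,
$$
\mu_k([-r,r])=r^{2-2k}\mu_k([-1,1]),\qquad\forall r>0.
$$
Hence $\mu_k=0$ for $k\ge3$, and $\mu_1$ is concentrated at $0$. So $\xi_1(h)$ is a fixed multiple of $(\int h)\Omega$. This means that, for some constant $\lambda$, the equation
\begin{align}
\label{eq:lambda}
[\tJ(f),\tJ(g)]=\lambda\,[J(f),J(g)]
\end{align}
holds on $\Omega$. For compactly supported $f,g$, both sides commute with all $T(h)$ supported far to the right. By (F3) the equation holds on a dense subspace of $e\sF$, and by taking adjoints it holds on $eC^\infty(P)$. By continuity it holds for all complex Schwartz functions $f,g$.

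\vs

Call $f$ a creation function if $J(\bar f)\Omega=0$. Then $\tJ(\bar f)\Omega=0$ too. So $\|\tJ(f)\Omega\|^2=\lambda\|J(f)\Omega\|^2$, and $0\le\lambda\le1$. For creation functions $f_i$ define
$$
\Theta:\ J(f_1)\cdots J(f_n)\Omega\ \longmapsto\ \tJ(f_1)\cdots\tJ(f_n)\Omega.
$$
By eq.\eqref{eq:lambda}, $\Theta$ is $\lambda^{n/2}$ times an isometry on the $n$-particle space, and the images for different $n$ are orthogonal.

Take a real $h\neq0$ in $C_c^\infty(\R)$. Write $T(h)\Omega=\tau_1+\tau_2$, where $\tau_1=QJ(h')\Omega\neq0$ is the one-particle part and $\tau_2=T_0(h)\Omega$ is the two-particle part. Since $eT(h)\Omega=T(h)\Omega$, we have $\langle\Theta\tau_1,T(h)\Omega\rangle=\|\tau_1\|^2$. Next, $[J(\bar f),T(h)]$ is a smeared current plus a constant, and $e$ commutes with $T(h)$. So for creation functions $f,g$,
$$
\langle\tJ(f)\tJ(g)\Omega,T(h)\Omega\rangle=\langle\Omega,[\tJ(\bar g),[\tJ(\bar f),T(h)]]\Omega\rangle=\lambda\,\langle J(f)J(g)\Omega,\tau_2\rangle.
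$$
Therefore $\eta=\Theta(\tau_1+\tau_2)$ satisfies $\langle\eta,T(h)\Omega\rangle=m$ and $\|\eta\|^2=\lambda m$, where $m=\|\tau_1\|^2+\lambda\|\tau_2\|^2>0$. The Cauchy-Schwarz inequality gives $m\le\lambda(\|\tau_1\|^2+\|\tau_2\|^2)$, that is, $\lambda\ge1$.

So $\lambda=1$ and $\Theta$ is an isometry. By induction on $n$, the projection $e$ preserves the norm of $J(f_1)\cdots J(f_n)\Omega$, and hence fixes this vector. These vectors are total in $\sF$.
\end{proof}

\section{The screening charge of an interval: operator $\mathbf{l}$}
\label{sec:l}

In this section, intervals have compact closure in $\R_+=(0,\infty)$, and diffeomorphisms $\gamma$ have compact support in $\R_+$. Fix a smooth probability density $\rho_0$ supported in $(-2,-1)$, and write $\langle f\rangle=\int f\rho_0$. Since $\bar b+\bar b^{-1}=Q$, everything below also applies with $\bar b$ in place of $b$.

\vs

For a probability density $\rho\in C_c^\infty(\R_+)$ define the normal operator
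$$
V_b[\rho]:=\exp\Big(b\,\varphi(\rho-\rho_0)+b^2\iint\log|x-y|\,\rho(x)\rho(y)\,dx\,dy\Big).
$$
Its adjoint is $V_{\bar b}[\rho]$. In terms of the exponential vectors ${\rm Exp}(u)=e^{a^\dagger(u)}\Omega$,
$$
V_b[\rho]\Omega=N[\rho]\,{\rm Exp}(b\,u_{\rho-\rho_0}),\qquad N[\rho]=\exp\Big(b^2\iint\log|x-y|\,(2\rho-\rho_0)(x)\rho_0(y)\,dx\,dy\Big).
$$
For $0<r<1$ one has $\|r^E{\rm Exp}(b\,u_{\rho-\rho_0})\|^2\le(1-r^2)^{-8}$. So the norms of the homogeneous components grow at most polynomially, uniformly in $\rho$. Hence, as the support of $\rho$ shrinks to a point $x$, the vector $V_b[\rho]\Omega$ converges as a functional on $C^\infty(E)$ to
$$
v_b(x):=N(x)\,{\rm Exp}(b\,u_{\delta_x-\rho_0}),\qquad N(x):=N[\delta_x].
$$
The function $N$ is smooth and nowhere zero on $\R_+$. Put $v_b(h)=\int h(x)v_b(x)\,dx$.

\begin{lemma}
\label{lem:bound}
For $h\in H^{1/2}$ supported in a fixed compact subset of $\R_+$, one has $v_b(h)\in\sF$ and $\|v_b(h)\|\le C\|h\|_{H^{1/2}}$.
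\end{lemma}

\begin{proof}
From $\langle{\rm Exp}(u),{\rm Exp}(u')\rangle=e^{\langle u,u'\rangle}$ we get
$$
\langle r^Ev_b(x),r^Ev_b(y)\rangle=\overline{M_r(x)}\,M_r(y)\,\big(1-r^2\,\overline{w(x)}w(y)\big)^{-2|b|^2},
$$
where $M_r(y)=N(y)\exp\big(|b|^2\langle u_{\rho_0},r^{2E}(\frac12u_{\rho_0}-u_{\delta_y})\rangle\big)$. The coefficients of $u_{\rho_0}$ decay rapidly, so $M_r$ converges in $C^\infty$ as $r\to1$. By the binomial series,
\begin{align}
\label{eq:norm}
\|r^Ev_b(h)\|^2=\sum_{m\ge0}\binom{m+2|b|^2-1}{m}r^{2m}\,\Big|\int h\,M_r\,w^m\,dx\Big|^2.
\end{align}
Since $|b|\le1$, the binomial coefficient is at most $m+1$. The integrals are Fourier coefficients of a smooth multiple of $h$ on the circle. So the sum is at most $C^2\|h\|^2_{H^{1/2}}$, uniformly in $r$.
\end{proof}

The indicator function $1_I$ of an interval just fails to lie in $H^{1/2}$. We therefore work with states in which the field tends slowly to $-\infty$ at the endpoints of $I$.

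\begin{definition}[adapted states]
Consider pairs $g=(\gamma,k)$, where $k\in H^{1/2}(\R)$ is real, compactly supported and bounded above. For a function $h$ on $\R_+$ put
$$
R_g:=U(\gamma)W(k)^*,\qquad h^g_b:=(h\circ\gamma)\,e^{b(k-\langle k\rangle)}.
$$
We say that $g$ is \emph{adapted} to a finite set $\Pi\subset\R_+$ if $|e^{bk(x)}|^2/|x-a|$ is integrable near each $a\in\gamma^{-1}\Pi$. Let $\sD_\Pi$ be the span of the vectors $R_g\Omega$ with $g$ adapted to $\Pi$.
\end{definition}

Let $\kappa_a\le0$ be a compactly supported function that is smooth away from $a$ and equals $-\big|\log|x-a|\big|^{1/3}$ near $a$. It belongs to $H^{1/2}$, because near $a$ it is the trace of a radial $H^1$ function on the plane. For any pair $g$ and any $\epsilon>0$, the pair
\begin{align}
\label{eq:g_epsilon}
g_\epsilon:=\Big(\gamma,\ k+\epsilon\sum_{a\in\gamma^{-1}\Pi}\kappa_a\Big)
\end{align}
is adapted to $\Pi$, and $R_{g_\epsilon}\to R_g$ strongly as $\epsilon\to0$. The vectors $W(f)\Omega$ are total, so $\sD_\Pi$ is dense.

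\vs

We record two estimates. Both follow from the formula $\iint|F(x)-F(y)|^2|x-y|^{-2}dx\,dy$ for the squared $H^{1/2}$-seminorm. First, $z\mapsto e^{bz}$ is bounded and Lipschitz on each half-line $(-\infty,z_0]$. So for $\chi\in C_c^\infty(\R)$,
\begin{align}
\label{eq:est1}
\|\chi e^{bk}\|_{H^{1/2}}\le C\,(1+\|k\|_{H^{1/2}}),
\end{align}
where $C$ depends only on $\chi$ and an upper bound for $k$. Second, choose $h_n\in C_c^\infty(I)$ with $0\le h_n\le1$ and $|h_n'|\le Cn$, equal to $1$ at the points of $I$ whose distance from $\partial I$ is at least $1/n$. For $h=h_n$ or $h=1_I$ one has $\int|h(x)-h(y)|^2|x-y|^{-2}dy\le C/{\rm dist}(x,\partial I)$. Hence, uniformly in $n$,
\begin{align}
\label{eq:est2}
\|hF\|^2_{H^{1/2}}\le C\Big(\|F\|^2_{H^{1/2}}+\int\frac{|F(x)|^2}{{\rm dist}(x,\partial I)}\,dx\Big).
\end{align}
The same holds for $h\circ\gamma$ and $\gamma^{-1}I$. In particular, $(1_I)^g_b\in H^{1/2}$ if $g$ is adapted to $\partial I$.

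\begin{lemma}
\label{lem:adjoint}
If $g$ and $g'$ are adapted to $\partial I$, then for $h=1_I$ one has
\begin{align}
\label{eq:adjoint}
\langle R_{g'}\Omega,\ R_g\,v_b(h^g_b)\rangle=\langle R_{g'}\,v_{\bar b}(h^{g'}_{\bar b}),\ R_g\Omega\rangle.
\end{align}
\end{lemma}

\begin{proof}
We first prove eq.\eqref{eq:adjoint} for real $h\in C_c^\infty(\R_+)$ and for pairs whose functions $k$ are smooth. By eq.\eqref{eq:W} and eq.\eqref{eq:U}, the operator $R_g^*V_b[\gamma_*\rho]R_g$ equals $V_b[\rho]$ times the number
$$
\exp\Big(b\int k(\rho-\rho_0)-bQ\int\rho\log\gamma'+b^2\iint\log\frac{\gamma(x)-\gamma(y)}{x-y}\,\rho(x)\rho(y)\,dx\,dy\Big).
$$
We have $bQ-b^2=1$, and $R_g^*R_{g'}\Omega\in C^\infty(E)$ by (F2). So, as the support of $\rho$ shrinks to $x$,
$$
\langle R_{g'}\Omega,V_b[\gamma_*\rho]R_g\Omega\rangle\ \longrightarrow\ \gamma'(x)^{-1}e^{b(k(x)-\langle k\rangle)}\,\langle R_g^*R_{g'}\Omega,v_b(x)\rangle.
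$$
Integrating this limit against $h(y)\,dy$, where $y=\gamma(x)$, gives the left hand side of eq.\eqref{eq:adjoint}. If we first move $V_b[\gamma_*\rho]$ to the other side of the inner product, the same computation gives the right hand side.

By Lem.\ref{lem:bound}, eq.\eqref{eq:adjoint} is preserved under limits in which the functions $k$ converge in $H^{1/2}$, while $h^g_b$ and $h^{g'}_{\bar b}$ converge weakly in $H^{1/2}$ with supports in a fixed compact subset of $\R_+$. Mollifying $k$ and using eq.\eqref{eq:est1}, we obtain it for all pairs and smooth $h$. Finally let $h=h_n\to1_I$, and use eq.\eqref{eq:est2}.
\end{proof}

Since $\sD_{\partial I}$ is dense, Lem.\ref{lem:adjoint} shows that the assignment
$$
R_g\Omega\ \longmapsto\ R_g\,v_b\big((1_I)^g_b\big)
$$
defines a linear operator on $\sD_{\partial I}$ with a densely defined adjoint. We denote its closure by $\bS_I$. This is our definition of the screening charge $\int_Ie^{b\varphi}$.

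\begin{lemma}[properties of the screening charge]
\label{lem:S}
The operator $\bS_I$ is nonzero and satisfies:
\begin{itemize}
\item[\rm (1)] $U(\gamma)\bS_IU(\gamma)^*=\bS_{\gamma I}$.
\item[\rm (2)] If a real $f\in C_c^\infty(\R)$ has a constant value $f_I$ on $I$, then $W(f)\bS_IW(f)^*=e^{b(f_I-\langle f\rangle)}\bS_I$.
\item[\rm (3)] If $\Pi\supset\partial I$, then $\sD_\Pi$ is a core for $\bS_I$.
\item[\rm (4)] If $a<a'<a''$, then $\bS_{(a,a'')}=\bS_{(a,a')}+\bS_{(a',a'')}$ on $\sD_{\{a,a',a''\}}$.
\end{itemize}
\end{lemma}

\begin{proof}
For an adapted pair $g=({\rm id},k)$ we have $\langle R_g\Omega,\bS_IR_g\Omega\rangle=\int_INe^{b(k-\langle k\rangle)}$. The derivative of this number in a suitable direction $f\in C_c^\infty(I)$ is nonzero, so $\bS_I\ne0$.

Up to phases, $U(\gamma_1)R_{(\gamma,k)}=R_{(\gamma_1\gamma,k)}$ and $W(f)^*R_{(\gamma,k)}=R_{(\gamma,k+f\circ\gamma)}$. This gives (1) and (2). Assertion (4) is the linearity of $v_b$.

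For (3), let $g$ be adapted to $\partial I$ and take $g_\epsilon$ as in eq.\eqref{eq:g_epsilon}. Since $\kappa_a\le0$, the functions $(1_I)^{g_\epsilon}_b$ stay bounded in $H^{1/2}$ as $\epsilon\to0$, by eq.\eqref{eq:est1} and eq.\eqref{eq:est2}. They converge almost everywhere to $(1_I)^g_b$. So $\bS_IR_{g_\epsilon}\Omega\to\bS_IR_g\Omega$ weakly. The closure of the graph of $\bS_I|_{\sD_\Pi}$ is weakly closed, and (3) follows.
\end{proof}

\begin{proposition}[the logarithm of the screening charge]
\label{prop:l}
There are self-adjoint operators $\bl_I$ and a constant $\zeta$ of modulus one such that $\bS_I=\zeta e^{b\bl_I}$ for all $I$. They satisfy:
\begin{itemize}
\item[\rm (1)] $U(\gamma)\bl_IU(\gamma)^*=\bl_{\gamma I}$, and $W(f)\bl_IW(f)^*=\bl_I+f_I-\langle f\rangle$ for $f$ constant on $I$.
\item[\rm (2)] If $I_1$ lies to the left of $I_2$, possibly with a common endpoint, then $[\bl_{I_1},\bl_{I_2}]=2\pi\ii$.
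\item[\rm (3)] If $a<a'<a''$ and $y=\bl_{(a',a'')}-\bl_{(a,a')}$, then $\bl_{(a,a'')}=\Phi(y)^{-1}\,\bl_{(a,a')}\,\Phi(y)$.
\end{itemize}
\end{proposition}

\begin{proof}
By (F3) and Cor.\ref{cor:34}(1), a bounded operator is a scalar if it commutes with the $U(\gamma)$ supported in $I$ and with the $W(f)$ for $f$ vanishing on $I$. Let $\bS_I=\nu|\bS_I|$ be the polar decomposition. Both factors commute with these $U(\gamma)$. For $f$ constant on $I$ and $\delta=f_I-\langle f\rangle$, conjugation by $W(f)$ multiplies $|\bS_I|$ by $e^{\delta\,{\rm Re}\,b}$ and $\nu$ by $e^{\ii\delta\,{\rm Im}\,b}$. So the nonzero projection $\nu^*\nu$ is a scalar, and $|\bS_I|$ is injective. Put
$$
\bl_I:=({\rm Re}\,b)^{-1}\log|\bS_I|.
$$
Then (1) holds. By the same criterion, $\nu e^{-\ii({\rm Im}\,b)\bl_I}$ is a scalar $\zeta$. It does not depend on $I$, by Lem.\ref{lem:S}(1).

\vs

For (2), take a probability density $\rho\in C_c^\infty(I_1)$, and let $F(x)=\int_{-\infty}^x(\rho-\rho_0)$. Then $e^{\ii t\varphi(\rho-\rho_0)}=W(-4\pi tF)$. By (1) and eq.\eqref{eq:W}, the unitary $e^{\ii t\bl_{I_1}}W(4\pi tF)$ commutes with every $W(f)$ for which $f$ vanishes on $I_1$. By (F1) it belongs to $\cA(I_1)$, so it commutes with $\bl_{I_2}$ by (1). Since $F$ vanishes on $I_2$ and $\langle F\rangle=-\frac12$, we get
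$$
e^{\ii t\bl_{I_1}}\,\bl_{I_2}\,e^{-\ii t\bl_{I_1}}=W(-4\pi tF)\,\bl_{I_2}\,W(-4\pi tF)^*=\bl_{I_2}-2\pi t.
$$

For (3), Lem.\ref{lem:sum} and Lem.\ref{lem:S}(3),(4) show that the normal operator $\Phi(y)^{-1}e^{b\bl_{(a,a')}}\Phi(y)$ extends the normal operator $e^{b\bl_{(a,a'')}}$. A normal operator has no proper normal extension, so the two are equal. Now take the logarithms of their absolute values.
\end{proof}

For real $b$, the charges of two disjoint intervals thus form an integrable representation of the quantum plane in the sense of \cite{FKi}, with $q=e^{\pi\ii b^2}$.

\section{The quantum cross-ratio: operator $\mathbf{x}$}
\label{sec:x}

For $0<a_1<a_2<a_3$ define
\begin{align}
\label{eq:x}
\bx(a_1,a_2,a_3,\infty):=\bl_{(a_1,a_2)}-\bl_{(a_2,a_3)}.
\end{align}
By Prop.\ref{prop:l}(1), this operator commutes with $\cV(a_1,a_2)$, with $\cV(a_2,a_3)$, and with all $W(f)$ supported outside $[a_1,a_3]$. So it is affiliated with $\cC(a_1,a_2,a_3,\infty)$. We define $\bx(a)$ for an arbitrary quadruple $a$ by transporting $\bx(1,2,3,\infty)$ as in eq.\eqref{eq:transport}. This agrees with eq.\eqref{eq:x}, by Prop.\ref{prop:l}(1). Thus $\bx(a)$ is affiliated with $\cC(a)$, and
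\begin{align}
\label{eq:covariance}
U(\gamma)\,\bx(a)\,U(\gamma)^*=\bx(\gamma a),\qquad\forall\gamma\in\Diff.
\end{align}
The last point of the quadruple plays a special role in this definition. The main point of the next proof is to remove it.

\begin{proposition}[the Chekhov-Fock relations]
\label{prop:CF}
The family $\bx$ is a quantum cross-ratio with parameter $b$.
\end{proposition}

\begin{proof}
For a tuple $(a_1,\ldots,a_5)$ abbreviate $\bx(a_i,a_j,a_k,a_l)$ to $\bx(ijkl)$. Put $p=\bx(1235)$ and $r=\bx(2345)$. We claim that
\begin{align}
\label{eq:pentagon}
[p,r]=2\pi\ii,\qquad\bx(1245)=\Phi(-r)^{-1}\,p\,\Phi(-r),\qquad\bx(1345)=\Phi(p)\,r\,\Phi(p)^{-1}.
\end{align}
By eq.\eqref{eq:covariance} we may assume that $a_5=\infty$ and $a_1>0$. Write $\bl_{ij}=\bl_{(a_i,a_j)}$, so that $p=\bl_{12}-\bl_{23}$ and $r=\bl_{23}-\bl_{34}$. Prop.\ref{prop:l}(2) gives $[p,r]=2\pi\ii$ and $[r,\bl_{12}]=[p,\bl_{34}]=0$. Prop.\ref{prop:l}(3) then gives
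$$
\bl_{12}-\bl_{24}=\Phi(-r)^{-1}\,p\,\Phi(-r),\qquad\bl_{13}-\bl_{34}=\Phi(-p)^{-1}(p+r)\Phi(-p).
$$
Together with eq.\eqref{eq:two_forms}, this proves the claim.

\vs

Now apply the first and third equations in eq.\eqref{eq:pentagon} to the rotated tuple $(a_3,a_4,a_5,a_1,a_2)$. With $s=\bx(3452)$ they read
$$
[s,\bx(4512)]=2\pi\ii,\qquad\bx(3512)=\Phi(s)\,\bx(4512)\,\Phi(s)^{-1}.
$$
By Cor.\ref{cor:34}(2) we have $\bx(3512)=p$ and $\bx(4512)=\bx(1245)$. Hence $[s,p]=2\pi\ii=[-r,p]$, and
$$
\Phi(s)^{-1}\,p\,\Phi(s)=\bx(1245)=\Phi(-r)^{-1}\,p\,\Phi(-r).
$$
Lem.\ref{lem:cancel} yields $s=-r$, that is, $\bx(3452)=-\bx(2345)$. This is (CF1).

\vs

Let $j\ne k$ be diagonals of a triangulation. Suppose that they are sides of a common triangle. Then their two quadrilaterals form a pentagon, which we can label so that the two diagonals are $\{a_2,a_5\}$ and $\{a_3,a_5\}$. In this case (CF2) and (CF3) are eq.\eqref{eq:pentagon} and eq.\eqref{eq:two_forms}. Otherwise the two quadrilaterals lie on opposite sides of some diagonal. Then $\bx_j$ and $\bx_k$ strongly commute, by eq.\eqref{eq:C_local} and (V2), and the flip at $k$ does not change the quadrilateral of $j$.
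\end{proof}

\begin{proposition}[the cross-ratios generate the Virasoro net]
\label{prop:generation}
Let $D\subset S^1$ be dense. For each interval $I$, the operators $\bx(a)$ with $a\subset D\cap I$ generate $\cV(I)$. The operators $\bx_j$ of the edges of the Farey tessellation act irreducibly on $\sH_c$.
\end{proposition}

\begin{proof}
Since $e^{\ii t\bx(a)}$ is strongly continuous in $a$, we may take $D=S^1$. By eq.\eqref{eq:C_local} and eq.\eqref{eq:covariance}, the algebras so generated form a covariant subnet of $\cV$. This subnet is nontrivial by (CF2), so it equals $\cV$ by (V3). For the last assertion take $D=\mathbb{Q}\cup\{\infty\}$. Every finite subset of $D$ lies in a polygon $\Pi$ that is a union of Farey triangles, and $\cX(\Pi)$ is generated by the operators of the Farey edges inside it.
\end{proof}

\section{A computation of the commutant $\mathcal{C}(\Pi)$}
\label{sec:commutant}

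Buchholz and Schulz-Mirbach \cite[\S4]{BS} showed that for $c>1$ the algebras of two adjacent intervals do not generate the algebra of their union. We now determine exactly what is missing, for any number of intervals.

\begin{theorem}[the commutant of a polygon is its Chekhov-Fock algebra]
\label{thm:commutant}
For every finite $\Pi\subset S^1$ with at least three points, $\cC(\Pi)=\cX(\Pi)$.
\end{theorem}

\begin{proof}
We know that $\cX(\Pi)\subset\cC:=\cC(\Pi)$. By Cor.\ref{cor:34}(1) and covariance, we may assume that $\Pi=\{a_0<\cdots<a_n,\infty\}$ with $a_0>0$ and $n\ge2$. Put $I_j=(a_{j-1},a_j)$ and $\bl_j=\bl_{I_j}$ for $1\le j\le n$. Then $\cX(\Pi)$ is generated by $\bx_k=\bl_k-\bl_{k+1}$, $1\le k\le n-1$. By Prop.\ref{prop:cyclic} and (F1) we have $\cC\subset\cA(a_0,a_n)$. So
\begin{align}
\label{eq:outside}
\bl_K\text{ commutes with }\cC\quad\text{if $K$ is disjoint from }(a_0,a_n).
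\end{align}
We shall construct an action of $\R^{n-1}$ on $\cC$ that translates the $\bx_k$ and fixes only the scalars.

\vs

\emph{Step 1: two families of flows.} The unitary $e^{\ii t\bl_j}$ commutes with each $\cV(I_k)$. By Prop.\ref{prop:l}(1) it normalizes $\cA(-\infty,a_0)$ and $\cA(a_n,\infty)$, which are the Virasoro algebras of the two remaining components. So conjugation by it defines a flow $\alpha^j_t$ on $\cC$.

For $m\in I_j$ put
$$
\by_j(m):=\bx(a_{j-1},m,a_j,\infty)=\bl_{(a_{j-1},m)}-\bl_{(m,a_j)}.
$$
This operator commutes with the algebras of all components of $S^1\setminus\Pi$ other than $I_j$. We claim that $e^{\ii t\by_j(m)}$ normalizes $\cV(I_j)$. Let $\Pi'\subset\overline{I_j}$ be a finite set containing $a_{j-1},m,a_j$. Triangulate $\Pi'\cup\{\infty\}$ using the triangles $(a_{j-1},m,a_j)$ and $(a_{j-1},a_j,\infty)$. Their common side carries the operator $-\by_j(m)$, and the other diagonals generate $\cX(\Pi')$. By (CF2), $e^{\ii t\by_j(m)}$ normalizes $\cX(\Pi')$. The claim follows from eq.\eqref{eq:C_local} and Prop.\ref{prop:generation}.

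So conjugation by $e^{\ii t\by_j(m)}$ defines a flow $\theta^j_t$ on $\cC$. It does not depend on $m$, because $m$ can be moved by diffeomorphisms supported in $I_j$, and these commute with $\cC$. Prop.\ref{prop:l} gives $[\by_j,\bl_k]=2\pi\ii\,\delta_{jk}$, and $[\by_j,\by_k]=0$ for $j\ne k$. Hence all the flows $\alpha^j,\theta^j$ commute.

\vs

\emph{Step 2: the common fixed points are scalars.} Let $Z\in\cC$ be fixed by all these flows. Choose $0<a_{-1}<a_0$, $a_{n+1}>a_n$ and $m_j\in I_j$. Let $\Pi'$ be any finite set containing $\Pi$ and these points. Triangulate it using the triangles $(a_{j-1},a_j,\infty)$ for $0\le j\le n+1$, and $(a_{j-1},m_j,a_j)$ for $1\le j\le n$.

By eq.\eqref{eq:outside} and invariance under the $\alpha^j$, the operator $Z$ commutes with the operators of the diagonals $\{a_j,\infty\}$, $0\le j\le n$. By invariance under the $\theta^j$, it commutes with those of $\{a_{j-1},a_j\}$, $1\le j\le n$. The quadrilateral of any other diagonal has its vertices in the closure of one component of $S^1\setminus\Pi$, so its operator commutes with $Z$ by eq.\eqref{eq:C_local}. Thus $Z$ commutes with every such $\cX(\Pi')$. By Prop.\ref{prop:generation} it is a scalar.

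\vs

\emph{Step 3: a relation at each vertex.} Let the flows with index $0$ or $n+1$ be trivial. We claim that
\begin{align}
\label{eq:vertex}
\alpha^j_t\,\theta^j_{-t}=\alpha^{j+1}_t\,\theta^{j+1}_t,\qquad0\le j\le n.
\end{align}
Write $a=a_j$, and for small $\epsilon>0$ put
$$
A_\epsilon=\big(e^{\ii t\bl_j}e^{-\ii t\bl_{(a_{j-1},a-\epsilon)}}\big)\,e^{\ii t\bl_{(a-\epsilon,a)}},\qquad B_\epsilon=\big(e^{\ii t\bl_{j+1}}e^{-\ii t\bl_{(a+\epsilon,a_{j+1})}}\big)\,e^{\ii t\bl_{(a,a+\epsilon)}}.
$$
The factor in parentheses is omitted from $A_\epsilon$ if $j=0$, and from $B_\epsilon$ if $j=n$. For every $\epsilon$, the unitaries $A_\epsilon$ and $B_\epsilon$ implement the two sides of eq.\eqref{eq:vertex} on $\cC$; in the two extreme cases this is eq.\eqref{eq:outside}. So, if $\beta_t$ denotes the quotient of the two sides,
\begin{align}
\label{eq:beta}
A_\epsilon B_\epsilon^*\,Z=\beta_t(Z)\,A_\epsilon B_\epsilon^*,\qquad\forall Z\in\cC.
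\end{align}
The factors in parentheses tend strongly to $1$ as $\epsilon\to0$, by Prop.\ref{prop:l}(1) and the continuity of $U$. Up to a phase independent of $\epsilon$, the middle part of $A_\epsilon B_\epsilon^*$ is
$$
X_\epsilon=e^{\ii t\,\bx(a-\epsilon,\,a,\,a+\epsilon,\,\infty)}.
$$
Every weak limit point of $X_\epsilon$ belongs to $\cC(a,\infty)=\mathbb{C}$. By dilation invariance, $\omega(t)=\langle\Omega,X_\epsilon\Omega\rangle$ does not depend on $\epsilon$. Hence $X_\epsilon\to\omega(t)$ weakly, and $A_\epsilon B_\epsilon^*$ tends weakly to a phase times $\omega(t)$. For small $t$ this is nonzero, so eq.\eqref{eq:beta} gives $\beta_t={\rm id}$. As $\beta$ is a one-parameter group, eq.\eqref{eq:vertex} holds for all $t$.

\vs

Let $\sigma^j_t$ be the flow in eq.\eqref{eq:vertex}. Then $\sigma^0$ and $\sigma^n$ are trivial, $\alpha^j_{2t}=\sigma^{j-1}_t\sigma^j_t$, and $\theta^j_{2t}=\sigma^{j-1}_t\sigma^j_{-t}$. By Step 2, the action $\sigma$ of $\R^{n-1}$ given by $\sigma^1,\ldots,\sigma^{n-1}$ fixes only the scalars. Conjugation by $e^{\ii t\bl_j}e^{-\ii t\by_j}$ adds $2\pi t$ to $\bl_k$ for $k\le j$, and adds $-2\pi t$ for $k>j$. Therefore
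$$
\sigma^j_t(\bx_k)=\bx_k+4\pi t\,\delta_{jk}.
$$

\emph{Step 4: Fourier analysis.} We finish by the averaging argument of Landstad duality \cite{L}. For $s,t\in\R^{n-1}$, the unitary $X(s)=e^{\ii\sum s_k\bx_k}$ satisfies $\sigma_t(X(s))=e^{4\pi\ii\,s\cdot t}X(s)$. Let $A=\int F(s)X(s)\,ds$ with $F\in C_c^\infty(\R^{n-1})$. By the Plancherel theorem, $\int\|\sigma_t(A)\xi\|^2dt=C_F\|\xi\|^2$ for every vector $\xi$. So for $Z\in\cC$ the matrix coefficients of $\sigma_t(A^*ZA)$ are continuous and integrable in $t$, and
$$
Z_s:=\int e^{-4\pi\ii\,s\cdot t}\,\sigma_t(A^*ZA)\,dt
$$
is a bounded operator in $\cC$. The operator $Z_sX(s)^*$ is fixed by $\sigma$, hence is a scalar. So $Z_s\in\cX(\Pi)$. An element of $\cX(\Pi)'$ therefore commutes with all $Z_s$. By the injectivity of the Fourier transform, it commutes with $A^*ZA$. Thus $A^*ZA\in\cX(\Pi)$. Letting $F$ run through an approximate identity, we get $Z\in\cX(\Pi)$.
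\end{proof}

\begin{corollary}[uniqueness]
\label{cor:unique}
Let $\bx'$ be a quantum cross-ratio on $\sH_c$ that satisfies eq.\eqref{eq:covariance}, with any parameter $b'$ such that $b'+1/b'>0$. Then $\bx'=\bx$ and $b'+1/b'=Q$.
\end{corollary}

\begin{proof}
By covariance $\bx'(a)$ is affiliated with $\cC(a)$. By Thm.\ref{thm:commutant}, $\bx'(a)=F(\bx(a))$ for a real Borel function $F$, and $F$ does not depend on $a$. With $p,r$ as in eq.\eqref{eq:pentagon} we have $[F(p),F(r)]=2\pi\ii$.

Fix $t\in\R$, and consider the functions $A\in L^\infty(\R)$ such that $e^{\ii sF(p)}A(r)e^{-\ii sF(p)}=e^{-2\pi\ii st}A(r)$ for all $s$. They form a weak-$*$ closed translation invariant subspace, which contains $e^{\ii tF}$. By Wiener's Tauberian theorem it contains a character $y\mapsto e^{\ii ky}$. This means that $F(y+2\pi k)=F(y)+2\pi t$ almost everywhere. The pairs $(k,t)$ with this property form a closed subgroup of $\R^2$. This subgroup is uncountable, so it contains a line, and the line is not $\{k=0\}$. Hence $F$ is affine. Now (CF1) and (CF2) give $F(y)=\pm y$.

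By (CF3), the operator $\Phi_{b'}(\pm p)\Phi_b(p)^{-1}$ commutes with $r$, so it is a constant. The behavior at $-\infty$ forces the sign $+$ and $\Phi_{b'}=\Phi_b$. Comparing the poles nearest to the real line gives $b'+1/b'=Q$.
\end{proof}

\section{A representation of the Ptolemy-Thompson group}
\label{sec:Thompson}

We realize $\mathsf{T}$ as the group of piecewise $\PSL(\mathbb{Z})$ homeomorphisms of $S^1$ with finitely many rational breakpoints. The stabilizer of a rational point in $\PSL(\mathbb{Z})$ is parabolic, so these maps are $C^1$ diffeomorphisms. Non-smooth diffeomorphisms of this kind were studied for conformal nets in \cite{DIT}. We give a direct argument for what we need.

\begin{proposition}
\label{prop:Thompson}
Let $g$ be an orientation preserving, piecewise smooth $C^1$ diffeomorphism of $S^1$. There is a unitary $U(g)$, unique up to a phase, such that $U(g)\bx(a)U(g)^*=\bx(ga)$ for all $a$.
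\end{proposition}

\begin{proof}
Uniqueness follows from Prop.\ref{prop:generation}. The maps $g$ for which $U(g)$ exists form a group containing $\Diff$. We use induction on the number of breakpoints. After composing with M\"obius maps, we may assume that $0$ is a breakpoint, $g(0)=0$ and $g'(0)=1$. Take $\chi\in C_c^\infty(-1,1)$ equal to $1$ near $0$. For small $\delta$, the map $\tilde g(x)=x+\chi(x/\delta)(g(x)-x)$ is a $C^1$ diffeomorphism whose only breakpoint is $0$, and $g\tilde g^{-1}$ has fewer breakpoints than $g$. So it suffices to treat $\tilde g$.

For large $n$, the map $g_n(x)=x+(1-\chi(2^nx))(\tilde g(x)-x)$ is a smooth diffeomorphism. On each side of $0$, the function $\tilde g(x)-x$ is smooth and vanishes to second order. Hence the dilation by $2^n$ conjugates $g_n^{-1}g_{n+1}$ to a diffeomorphism supported in $[-1,1]$ that is ${\rm id}+O(2^{-n})$ in every $C^r$-norm. Join the latter to the identity linearly. By (V1), the vacuum ray moves along this path with speed $O(2^{-n})$. Dilations fix $\Omega$, so we can choose the phases inductively to have
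$$
\|U(g_{n+1})\Omega-U(g_n)\Omega\|=O(2^{-n}).
$$
The $U(g_n)$ commute with $\cV(1,2)$, for which $\Omega$ is cyclic. So they converge strongly to an isometry $Y$. For each $a$ we have $g_na=\tilde ga$ for large $n$, and thus $Ye^{\ii t\bx(a)}=e^{\ii t\bx(\tilde ga)}Y$. The range of $Y$ is invariant under all $e^{\ii t\bx(a)}$, so $Y$ is unitary by Prop.\ref{prop:generation}.
\end{proof}

We also check that $\bx$ quantizes the function it is meant to quantize.

\begin{proposition}[the classical limit]
\label{prop:classical}
Fix $\gamma\in\Diff$ and a quadruple $a$. As $b\to0$, the spectral measure of $b\,\bx(a)$ in the state $U(\gamma)^*\Omega$ converges weakly to the point mass at $\log{\rm cr}(\gamma a)$.
\end{proposition}

\begin{proof}
By covariance and M\"obius invariance, we may assume that $\gamma={\rm id}$ and that $a$ is as in eq.\eqref{eq:x}. For $2b^2\le1$, the binomial coefficients in eq.\eqref{eq:norm} with $m\ge1$ are at most $2b^2$. So $v_b$ is bounded for the $L^2$-norm. Using eq.\eqref{eq:g_epsilon} we find that $\Omega\in{\rm Dom}(\bS_I)$ and $\bS_I\Omega=v_b(1_I)$. In particular $\langle\Omega,\bS_I\Omega\rangle=\int_IN>0$, so $\zeta=1$.

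As $b\to0$, the functions $N$ and $M_1$ tend to $1$ uniformly on $I$. By eq.\eqref{eq:norm}, the mean of $e^{b\bl_I}$ in the vacuum tends to the length $|I|$, and its variance tends to $0$. Hence $e^{\ii tb\bl_I}\Omega\to|I|^{\ii t}\Omega$. Finally, $e^{\ii tb\bx(a)}$ equals $e^{\ii tb\bl_{(a_1,a_2)}}e^{-\ii tb\bl_{(a_2,a_3)}}$ times a phase tending to $1$. So $e^{\ii tb\bx(a)}\Omega\to{\rm cr}(a)^{\ii t}\Omega$.
\end{proof}

\begin{theorem}[the main result]
\label{thm:main}
Let $c>1$, and let $b$ be as in eq.\eqref{eq:c}.
\begin{itemize}
\item[\rm (1)] On $\sH_c$ there is exactly one quantum cross-ratio $\bx$ with parameter $b$ that is covariant under $\Diff$. There is none for a parameter that corresponds to a different central charge.
\item[\rm (2)] The operators $\bx(a)$ with $a\subset I$ generate $\cV(I)$. The operators of the Farey tessellation act irreducibly on $\sH_c$.
\item[\rm (3)] For every ideal polygon $\Pi$, the Chekhov-Fock algebra $\cX(\Pi)$ is the commutant of the operators $U(\gamma)$ with $\gamma$ fixing the vertices of $\Pi$.
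\item[\rm (4)] The representation $U$ extends to a projective unitary representation of the group of piecewise smooth $C^1$ diffeomorphisms. Its restriction to $\mathsf{T}$ implements the Chekhov-Fock action of $\mathsf{T}$ on the operators of the Farey tessellation. The subgroup $\PSL(\mathbb{Z})$ fixes the vacuum.
\item[\rm (5)] As $c\to\infty$, the operator $b\,\bx(a)$ tends to the shear coordinate $\gamma\mapsto\log{\rm cr}(\gamma a)$, in the sense of Prop.\ref{prop:classical}.
\end{itemize}
\end{theorem}

\begin{proof}
Part (1) is Prop.\ref{prop:CF} and Cor.\ref{cor:unique}. Part (2) is Prop.\ref{prop:generation}, part (3) is Thm.\ref{thm:commutant} with Lem.\ref{lem:stabilizer}, and part (5) is Prop.\ref{prop:classical}. For (4), the uniqueness in Prop.\ref{prop:Thompson} shows that $g\mapsto U(g)$ is a projective representation. Let $g\in\mathsf{T}$, and let $\tau$ be the Farey tessellation. Conjugation by $U(g)$ sends the operator of an edge $j$ of $\tau$ to the operator of the edge $gj$ of $g\tau$. The tessellation $g\tau$ is obtained from $\tau$ by finitely many flips \cite{P}. So the latter operator is expressed through those of $\tau$ by (CF1) and (CF3), which is the definition of the Chekhov-Fock action.
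\end{proof}

\section{Further discussion}

The Hilbert space of 3d gravity on the disc for negative cosmological constant has two chiral halves, $\sH_c\otimes\overline{\sH_c}$. By Thm.\ref{thm:main} it carries two commuting systems of shear operators $\bx_j$ and $\widetilde{\bx}_j$ with opposite commutators, and a flip acts through $\Phi(\bx_k)\Phi(\widetilde{\bx}_k)^{-1}$. This is the form of the intertwiner of \cite{FG} that Kim and Scarinci \cite{KS} use for negative cosmological constant. So on the disc, the relations of their quantization are realized irreducibly on the vacuum representation of the Brown-Henneaux symmetry algebra.

\vs

The irreducibility in Thm.\ref{thm:main}(2) concerns the shear operators. We do not know whether the representation of the group $\mathsf{T}$ alone is irreducible, and we have not compared its central extension with those of \cite{FS} and \cite{K16}. We also do not claim that our representation of the shear operators is unitarily equivalent to an infinite tensor product model as in \cite{FKi}.

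\vs

Another question is the extension to higher rank, where one expects a $W$-algebra in place of the Virasoro algebra, and configurations of flags in place of polygons. The construction of \S\ref{sec:l} applies to each simple root separately. However, a triangle of flags has moduli of its own, so the analog of Cor.\ref{cor:34}(1) should fail, and the proof of the cyclic symmetry in \S\ref{sec:x} would need a new idea.

\end{document}
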